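\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\G{{\mathcal G}}
\def\tr{{\mathrm{Tr}}}
\def\Var{{\mathrm{Var}}}
\def\TV{{\mathrm{TV}}}

\title[Mean field approximations of the Potts model]{Mean field approximations of the Potts model: Asymptotically sharp thresholds for counting and mixing on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
At which temperatures can the partition function of the ferromagnetic $q$-state Potts model be approximated efficiently on \emph{every} graph of maximum degree $\Delta$? The problem is known to be \#BIS-hard when the inverse temperature exceeds the order-disorder threshold $\beta_o(q,\Delta)$ of random regular graphs. We give a deterministic approximation scheme up to $(1-o(1))\beta_o(q,\Delta)$, where the $o(1)$ vanishes as $q+\Delta\to\infty$. In particular, $q \ge 3$ may be fixed, whereas earlier results of this precision require $q$ to be much larger than $\Delta$. We also show that the Glauber dynamics mixes in logarithmic time on all graphs of large maximum degree up to the mean field spinodal point, which is sharp. Both proofs use a comparison with independent spins (for the dynamics, an analogue of Lacker's independent projection), applied locally so that its error does not grow with the size of the graph.
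\end{abstract}

\maketitle

\section{Introduction}

Let $q \ge 3$ and $\Delta \ge 3$ be integers, and let $\G_\Delta$ be the class of finite simple graphs of maximum degree at most $\Delta$. For $G=(V,E) \in \G_\Delta$ with $n$ vertices and $\beta > 0$, the \emph{ferromagnetic Potts model} is the probability measure on $\{1,\ldots,q\}^V$ given by
\begin{equation}
\rho_{G,\beta}(\sigma) = \frac{1}{Z_G(w)}\prod_{xy \in E}\big(1+w1_{\{\sigma_x=\sigma_y\}}\big), \qquad w := e^\beta-1. \label{def:potts}
\end{equation}
The normalizing constant $Z_G(w)$ is the \emph{partition function}, a polynomial in $w$. For which $\beta$ can it be approximated in polynomial time on all of $\G_\Delta$? For which $\beta$ does the Glauber dynamics mix rapidly on all of $\G_\Delta$? Each question has a natural candidate answer which is known to be an upper bound. Asymptotically matching lower bounds have been available only when $q$ is large compared to $\Delta$.

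We approach both questions by comparison with independent spins. Set $b := \beta\Delta$, and let $A$ be the adjacency matrix of $G$ divided by $\Delta$. Define the \emph{local field} $m_x(\sigma) \in \R^q$ and the function $\pi:\R^q\to\R^q$ by
\begin{equation}
m_x^i(\sigma) := \sum_{y \in V} A_{xy}\Big(1_{\{\sigma_y=i\}}-\frac1q\Big), \qquad \pi^i(m) := \frac{e^{bm^i}}{\sum_{j} e^{bm^j}}. \label{def:localfield}
\end{equation}
Under $\rho_{G,\beta}$, the law of $\sigma_x$ given the other spins is $\pi(m_x(\sigma))$. In the \emph{Glauber dynamics}, each vertex redraws its spin from this law at rate one. If every local field is replaced by its expectation, then independent spins stay independent, and their laws evolve by
\begin{equation}
\frac{d}{dt}\mu_x = \pi\Big(\sum_{y} A_{xy}\big(\mu_y-\tfrac1q\mathbf{1}\big)\Big) - \mu_x, \qquad x \in V. \label{def:projection}
\end{equation}
This is the analogue for spins of the \emph{independent projection} studied by Lacker \cite{Lacker} for diffusions. Its stationary points are the solutions of the mean field equations.

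As in \cite[Section 2.6]{Lacker}, the price of this replacement is the total variance of the local fields, which is of order $\tr(AA^\top) \le n/\Delta$. Used globally, this is far too crude for our questions, in which $\Delta$ is fixed and $n \to \infty$: an approximation scheme must determine $\log Z_G$ to within $o(1)$. We therefore compare with independent spins on a single cluster, or with the projection on a single ball, and pay for the variance only there.

\begin{example} \label{ex:complete}
Consider the complete graph, with $b$ fixed and $\Delta\to\infty$. The state in which one color has probability $1/q+u$ and the others are equally likely is stationary for \eqref{def:projection} exactly when $g_b(u)=u$, where
\[
g_b(u) := \frac{1}{1+(q-1)e^{-bqu/(q-1)}}-\frac1q .
\]
Two thresholds result. A solution $u>0$ first appears at the \emph{spinodal point} $b_s(q)$, and an ordered solution first minimizes the free energy at the \emph{critical point} $b_c(q)$:
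\begin{equation}
b_s(q) := \sup\{b \ge 0 : g_b(u)<u \text{ for all } u \in (0,1]\}, \qquad b_c(q) := \frac{2(q-1)}{q-2}\log(q-1). \label{def:thresholds}
\end{equation}
One has $b_s(q)<b_c(q)$; see \cite{Cuff}, where the inverse temperature is our $b/2$. We will use the formula for $b_c$ at all real arguments greater than $2$.
\end{example}

We show that these two numbers answer the two questions on arbitrary graphs, to first order in $\Delta$.

\subsection{Approximate counting}
Galanis, \v{S}tefankovi\v{c}, Vigoda, and Yang \cite{GSVY} proved that approximating $Z_G$ on $\G_\Delta$ is \#BIS-hard (as hard as approximately counting independent sets in bipartite graphs) for every $\beta$ larger than
\begin{equation}
\beta_o(q,\Delta) := \log\frac{q-2}{(q-1)^{1-2/\Delta}-1}. \label{def:betao}
\end{equation}
As $\Delta\to\infty$, we have $\Delta\beta_o \to b_c(q)$. Whether efficient algorithms exist below $\beta_o$ has remained open, and for fixed $q$ and large $\Delta$ the known algorithms stop a constant factor short. We remove this factor in Section \ref{se:main:counting}.

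\subsection{Mixing of the Glauber dynamics}
For $b>b_s(q)$, the Glauber dynamics is exponentially slow on the complete graph \cite{Cuff}. We show in Section \ref{se:main:mixing} that for $b<b_s(q)$ it is fast on every graph in $\G_\Delta$, once $\Delta$ is large. The counting result thus extends into a range of temperatures where the Glauber dynamics fails.

\section{Main results}

We first fix notation. For $S \subset V$, let $e(S)$ be the number of edges inside $S$, let $G-S$ be the subgraph induced on $V \setminus S$, and let $B_R(S)$ be the set of vertices within distance $R$ of $S$. The Fortuin--Kasteleyn expansion reads
\[
Z_G(w) = \sum_{F \subset E} q^{\kappa(F)}w^{|F|},
\]
where $\kappa(F)$ is the number of connected components, or \emph{clusters}, of $(V,F)$. The \emph{random-cluster measure} is $\phi_{G,w}(F) := q^{\kappa(F)}w^{|F|}/Z_G(w)$. We write $C_x$ for the vertex set of the cluster of $x$, and $x \leftrightarrow y$ for the event $y \in C_x$. Giving each cluster an independent uniform color produces a sample from $\rho_{G,\beta}$. Background may be found in \cite{Grimmett}.

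\subsection{Approximate counting} \label{se:main:counting}

The gap left by our first theorem is measured by
\[
\varepsilon = \varepsilon(q,\Delta) := \sqrt{\frac{\log\Delta}{\Delta\log(q-1)}}.
\]

\begin{theorem} \label{th:main}
Suppose $0<\beta \le (1-2000\,\varepsilon)\,\beta_o(q,\Delta)$, and let $w=e^\beta-1$.
\begin{enumerate}[(i)]
\item With $a:=\varepsilon\log(q-1)$, for every $G \in \G_\Delta$, vertex $x$, and $k \ge 1$,
\[
\phi_{G,w}(|C_x| \ge k) \le \frac{q\,e^{-ak}}{1-e^{-a}}.
\]
\item There is an open set $\Omega \subset \C$ containing $[0,w]$ on which $Z_G$ has no zeros, for any $G \in \G_\Delta$.
\item Let $w$ be rational. Given $G \in \G_\Delta$ and $\tau \in (0,1)$, a deterministic algorithm computes $Z_G(w)$ to within a factor $e^{\pm\tau}$, and a randomized algorithm samples from $\rho_{G,\beta}$ to within total variation distance $\tau$. Both run in time polynomial in $n/\tau$, with exponent depending on $(q,\Delta,\beta)$.
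\end{enumerate}
\end{theorem}

The constant $2000$ has not been optimized. Since $\varepsilon \to 0$ as $q+\Delta \to \infty$, combining Theorem \ref{th:main} with \cite{GSVY} locates the computational threshold asymptotically.

\begin{corollary} \label{co:threshold}
Let $\delta>0$. For all but finitely many pairs $(q,\Delta)$, the Potts partition function on $\G_\Delta$ admits a deterministic fully polynomial-time approximation scheme for $\beta \le (1-\delta)\beta_o(q,\Delta)$, and is \#BIS-hard to approximate for $\beta>\beta_o(q,\Delta)$.
\end{corollary}

\begin{remark}
Parts (i) and (ii) are asymptotically sharp without any complexity assumption. The limiting free energy of $\Delta$-regular graphs of growing girth is not analytic at $\beta_o$ \cite{BBC}. By Vitali's theorem, (ii) therefore fails for $\beta>\beta_o$, and by Theorem \ref{th:zeros} below so does any uniform exponential tail bound. On the other hand, we do not reach the exact threshold for a fixed pair $(q,\Delta)$. The window between $(1-2000\,\varepsilon)\beta_o$ and $\beta_o$ remains open.
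\end{remark}

Theorem \ref{th:main} is deduced from two results. The first is a local proximity estimate. It compares the law of one cluster with its law under independent spins, at a cost proportional to the size of that cluster.

\begin{theorem} \label{th:proximity}
Let $G$ be $\Delta$-regular and $v \in V$. Let $r \in (2,q]$ be real, and suppose $0<b \le b_c(r)$. Then there is a probability measure $Q$ on the subsets of $V$ such that, for every $S \ni v$,
\[
\phi_{G,w}(C_v=S) \le q\,Q(S)\exp\bigg(-|S|\bigg(\int_r^q \frac{t-b}{t^2}\,dt - \sqrt{\frac{8b\log\Delta}{\Delta}} - \frac{2}{\Delta}\bigg)\bigg).
\]
\end{theorem}

The idea is as follows. If $S$ has color $1$ and the remaining spins are uniform, then the averaged field in favor of color $1$ is $bA1_S$. Independent spins in essentially this field produce the cluster $S$ at least as often as a natural upper bound for the Potts model does, provided $b$ is below the mean field critical point. The field depends on $S$, so this cannot yet be summed over $S$. But the field can be estimated from a sparse sample of $S$, and the estimation error is governed by $\sum_{y \in S}(AA^\top)_{yy}=|S|/\Delta$. Using $r<q$ colors in the independent system supplies the exponential gain.

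The second result involves no asymptotics and holds at any temperature.

\begin{theorem} \label{th:zeros}
Let $w_*>0$. Suppose there are $K,a>0$ such that $\phi_{G,w_*}(|C_x| \ge k) \le Ke^{-ak}$ for all $G \in \G_\Delta$, all vertices $x$, and all $k$. Then there is an open set $\Omega \subset \C$ containing $[0,w_*]$ on which $Z_G$ has no zeros, for any $G \in \G_\Delta$.
\end{theorem}

The hypothesis concerns only free boundary conditions. This matters, because above the tree uniqueness threshold there is no decay of correlations under worst-case boundary conditions.

\subsection{Mixing of the Glauber dynamics} \label{se:main:mixing}

Let $(X_t)_{t \ge 0}$ denote the Glauber dynamics.

\begin{theorem} \label{th:mixing}
Let $0<\bar b<b_s(q)$. There exist $\Delta_0$ and $T$, depending only on $(q,\bar b)$, with the following property. For every $\Delta \ge \Delta_0$, $\beta \le \bar b/\Delta$, $G \in \G_\Delta$, and initial configuration,
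\[
\|\mathrm{Law}(X_t)-\rho_{G,\beta}\|_{\TV} \le n\,2^{-\lfloor t/T\rfloor}, \qquad \forall t \ge 0.
\]
\end{theorem}

Hence $O(n\log n)$ single-site updates suffice, with a constant independent of $\Delta$. The threshold cannot be raised: for $b>b_s(q)$ and $\beta=b/(\Delta+1)$, the mixing time on the complete graph $K_{\Delta+1}$ is exponential in $\Delta$ \cite{Cuff}.

\subsection{Related work}

For $q=2$, Jerrum and Sinclair \cite{JS} approximate the partition function at all temperatures. For $q \ge 3$ and unbounded degrees, the problem is \#BIS-hard by work of Goldberg and Jerrum \cite{GJ}.

On $\G_\Delta$, coupling arguments give rapid mixing for $\beta<2/\Delta$, and up to $(1-o(1))(\log q)/(\Delta-1)$ as $q \to \infty$ with $\Delta$ fixed \cite{BGP,BCCPSV}. Coulson, Davies, Kolla, Patel, and Regts \cite{CDKPR} give a deterministic algorithm up to roughly $(\log q)/\Delta$, which is about half of $\beta_o$ for large $q$. Borgs, Chayes, Helmuth, Perkins, and Tetali \cite{BCHPT} reach $3(\log q)/(2\Delta)$ when $q$ is sufficiently large in terms of $\Delta$. The closest result to Corollary \ref{co:threshold} is due to Carlson, Davies, Fraiman, Kolla, Potukuchi, and Yap \cite{CDFKPY}, who reach $(1-\delta)\beta_o$ by cluster expansion when $\Delta$ is large and $q$ exceeds a large power of $\Delta$. To our knowledge, neither $b_s(q)$ nor $b_c(q)$ had been reached on general graphs for any fixed $q \ge 3$. Much more is known for random regular graphs \cite{BBC,CGGRSV,HJP}, and for high-dimensional lattices by reflection positivity \cite{BiskupChayes}.

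Global mean field approximations of $\log Z_G$, with error $o(n)$ when $\tr(AA^\top)=o(n)$, are due to Basak and Mukherjee \cite{BM}; see also \cite{CD,JKR,LMY}. Several other ingredients are borrowed. Describing a set by a sparse random sample is the empirical method of Maurey \cite{Pisier}, and is also the starting point of Sapozhenko's container method \cite{Sapozhenko}. Proving zero-freeness by showing inductively that complex ratios stay near real ones is a standard strategy, as in \cite{LSS}. Our use of the total influence of a distant sphere is close in spirit to \cite{CFGZZ}, where a hypothesis under all boundary conditions is used. Theorem \ref{th:mixing} relies on path coupling \cite{BD} after a burn-in period, as in \cite{DFHV} for colorings and \cite{Cuff} for the complete graph.

\subsection{Outline of the rest of the paper}

Section \ref{se:prelim} collects standard facts. Sections \ref{se:proximity} and \ref{se:zeros} prove Theorems \ref{th:proximity} and \ref{th:zeros}, and Section \ref{se:counting} combines them to prove Theorem \ref{th:main}. Section \ref{se:mixing}, which can be read on its own, proves Theorem \ref{th:mixing}.

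\section{Preliminaries} \label{se:prelim}

We use three properties of the random-cluster measure. The first two are algebraic, and they hold for complex $w$ whenever the partition functions in the denominators are nonzero.

First, adding an edge $e=uv$ to a configuration multiplies its weight by $w$ if $u \leftrightarrow v$, and by $w/q$ otherwise. Thus
\begin{equation}
\frac{Z_G(w)}{Z_{G-e}(w)} = 1+\frac{w}{q}+w\Big(1-\frac1q\Big)\phi_{G-e,w}(u \leftrightarrow v). \label{eq:edge}
\end{equation}

Second, let $N_S(w) := \sum_F w^{|F|}$, the sum being over sets $F$ of edges inside $S$ such that $(S,F)$ is connected. For $x \in S$,
\begin{equation}
\phi_{G,w}(C_x=S) = q\,N_S(w)\,\frac{Z_{G-S}(w)}{Z_G(w)}, \label{eq:cluster}
\end{equation}
and given $C_x=S$, the configuration on $G-S$ has law $\phi_{G-S,w}$.

Third, we have \emph{monotonicity}: if $H$ is a subgraph of $G$ and $0 \le w \le w'$, then $\phi_{H,w}$ is stochastically dominated by $\phi_{G,w'}$. See \cite[Chapter 3]{Grimmett}.

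The critical point $b_c$ enters through the following inequality of Kearns and Saul \cite{KS}, whose short proof we include.

\begin{lemma} \label{le:KS}
Let $r>2$ and $z(t):=(e^t+r-1)/r$. For all $t \in \R$,
\[
\frac{t}{r} \le \log z(t) \le \frac{t}{r}+\frac{r-1}{r}\,\frac{t^2}{2b_c(r)}.
\]
\end{lemma}
\begin{proof}
The lower bound is Jensen's inequality. With $\ell=\log(r-1)$, we have $z(t)=e^{t/2}\cosh((t-\ell)/2)/\cosh(\ell/2)$. The function $y \mapsto \log\cosh\sqrt{y}$ is concave, because $\tanh(u)/u$ is decreasing for $u>0$. Bounding it by its tangent at $y=\ell^2/4$ gives
\[
\log z(t) \le \frac t2+\frac{\tanh(\ell/2)}{4\ell}(t^2-2t\ell).
\]
This is the claim, since $\tanh(\ell/2)=(r-2)/r$.
\end{proof}

Lastly, we record two known results on zeros.

\begin{lemma}[Barvinok--Sober\'on \cite{BS}] \label{le:disc}
There is an absolute constant $c>0$ such that $Z_G(w) \ne 0$ for all $G \in \G_\Delta$ and all complex $w$ with $|w| \le c/\Delta$.
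\end{lemma}

\begin{lemma}[Barvinok {\cite[Section 2.2]{Barvinok}}, Patel--Regts \cite{PR}] \label{le:interpolation}
Fix $q$, $\Delta$, and a rational $w>0$. Suppose there is an open set containing $[0,w]$ on which $Z_G$ has no zeros, for any $G \in \G_\Delta$. Then a deterministic algorithm computes $Z_G(w)$ to within a factor $e^{\pm\tau}$, for $G \in \G_\Delta$, in time polynomial in $n/\tau$.
\end{lemma}

\section{Proof of the proximity estimate, Theorem \ref{th:proximity}} \label{se:proximity}

We may assume that $S \ni v$ is connected, as otherwise there is nothing to prove. Write $k=|S|$ and $s=A1_S$, so that $x$ has $\Delta s_x$ neighbors in $S$. With $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the Euclidean inner product and norm on $\R^V$, regularity of $G$ gives
\begin{equation}
\sum_{x \in V}s_x=k, \qquad \beta e(S)=\frac b2\langle 1_S,s\rangle. \label{eq:regular}
\end{equation}

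\subsection{Removing the rest of the graph}
The graph $G$ is obtained from $G-S$ by adding $k$ isolated vertices and then $\Delta k-e(S)$ edges. Each vertex multiplies the partition function by $q$. By \eqref{eq:edge} and Jensen's inequality, each edge multiplies it by at least $1+w/q \ge e^{\beta/q}$. Hence \eqref{eq:cluster} yields $\phi_{G,w}(C_v=S) \le q\,\psi_q(S)$, where
\[
\psi_t(S) := t^{-k}N_S(w)\exp\Big(-\frac{bk-\beta e(S)}{t}\Big), \qquad t>0.
\]
Since $\partial_t\log\psi_t(S) \le -k(t-b)/t^2$, we obtain
\begin{equation}
\phi_{G,w}(C_v=S) \le q\,\psi_r(S)\exp\bigg(-k\int_r^q\frac{t-b}{t^2}\,dt\bigg). \label{eq:step1}
\end{equation}
It remains to bound $\psi_r$ by a probability measure.

\subsection{Independent spins in a given field}
Let $f \in \R^V$ and $h=bf$. Color the vertices red independently, with $x$ red with probability
\[
\lambda_x := \frac{e^{h_x}}{e^{h_x}+r-1}=\frac{e^{h_x}}{r\,z(h_x)},
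\]
where $z$ is as in Lemma \ref{le:KS}. Independently, open each edge with probability $1-e^{-\beta}$. Let $Q_f$ be the law of the set of vertices joined to $v$ by an open path of red vertices, this set being empty if $v$ is not red.

The set equals $S$ exactly when three independent events occur: all of $S$ is red, the open edges inside $S$ connect it, and each $x \notin S$ is either not red or has no open edge to $S$. Therefore
\begin{equation}
Q_f(S) = e^{-\beta e(S)}N_S(w)\prod_{x \in S}\frac{e^{h_x}}{r\,z(h_x)}\prod_{x \notin S}\frac{z(h_x-bs_x)}{z(h_x)}. \label{eq:Qf}
\end{equation}
This depends only on the values of $f$ on $B_1(S)$. The factor $N_S(w)$ cancels in the ratio $\psi_r(S)/Q_f(S)$, and \eqref{eq:regular} gives
\[
\log\frac{\psi_r(S)}{Q_f(S)} = -\frac{bk}{r}+\frac b2\Big(1+\frac1r\Big)\langle 1_S,s\rangle-\langle 1_S,h\rangle+\sum_{x \in V}\log z(h_x)-\sum_{x \notin S}\log z(h_x-bs_x).
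\]
Apply the upper bound of Lemma \ref{le:KS} to the first sum and the lower bound to the second. Since $\sum_{x \notin S}s_x=k-\langle 1_S,s\rangle$, the two sums together are at most
\[
\frac1r\langle 1_S,h\rangle+\frac br\big(k-\langle 1_S,s\rangle\big)+\frac{r-1}{r}\,\frac{\|h\|^2}{2b_c(r)}.
\]
Using $h=bf$ and $b \le b_c(r)$, we arrive at
\begin{equation}
\log\frac{\psi_r(S)}{Q_f(S)} \le \frac{r-1}{r}\,\frac b2\,\Phi(f), \qquad \Phi(f) := \langle 1_S,A1_S\rangle-2\langle 1_S,f\rangle+\|f\|^2. \label{eq:step2}
\end{equation}

If $A$ is positive semidefinite, the averaged field $f=A1_S$ satisfies $\Phi(f) \le 0$. To allow for negative eigenvalues we use instead $\bar A := (A+A^2)/2$. The spectrum of $A$ lies in $[-1,1]$, so $\bar A^2 \preceq A^2$, and
\begin{equation}
\Phi(\bar A1_S) = \langle 1_S,(\bar A^2-A^2)1_S\rangle \le 0. \label{eq:meanfield}
\end{equation}

\subsection{Estimating the field from a sample}
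Fix $\eta \in (0,1]$, and for $U \subset V$ set $f^U := \eta^{-1}\bar A1_U$. Let $\mathbf{U} \subset V$ contain each vertex independently with probability $\Delta^{-4}$, and define the probability measure
\[
Q := \E\big[Q_{f^{\mathbf U}}\big].
\]
This measure does not depend on $S$.

The value $f^U_x$ depends only on $U \cap B_2(x)$, so $Q_{f^U}(S)$ depends only on $U \cap B_3(S)$. Also, $|B_3(S)| \le k\Delta^3$. For every $U \subset S$, it follows that
\[
Q(S) \ge \PP\big(\mathbf U \cap B_3(S)=U\big)\,Q_{f^U}(S) \ge \Delta^{-4|U|}e^{-2k/\Delta}\,Q_{f^U}(S),
\]
where we used $1-\Delta^{-4} \ge \exp(-2\Delta^{-4})$. Combined with \eqref{eq:step2}, this gives
\begin{equation}
\log\frac{\psi_r(S)}{Q(S)} \le 4|U|\log\Delta+\frac{2k}{\Delta}+\frac{r-1}{r}\,\frac b2\,\Phi(f^U), \qquad \forall U \subset S. \label{eq:step3}
\end{equation}

Now average \eqref{eq:step3} over a random $U$ which retains each vertex of $S$ independently with probability $\eta$. Then $\E|U|=\eta k$ and $\E f^U=\bar A1_S$. As $\Phi$ is quadratic, \eqref{eq:meanfield} shows that the only remaining cost is the total variance of the fields:
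\[
\E\,\Phi(f^U) \le \sum_{x \in V}\Var(f^U_x) = \frac{1-\eta}{\eta}\sum_{y \in S}(\bar A^2)_{yy} \le \frac{1-\eta}{\eta}\sum_{y \in S}(A^2)_{yy}=\frac{1-\eta}{\eta}\,\frac{k}{\Delta}.
\]
Hence
\[
\frac1k\log\frac{\psi_r(S)}{Q(S)} \le 4\eta\log\Delta+\frac{b(1-\eta)}{2\eta\Delta}+\frac{2}{\Delta}.
\]
Choose $\eta=\min\big(1,\sqrt{b/(8\Delta\log\Delta)}\big)$, which does not depend on $S$. Each of the first two terms is then at most $\sqrt{2b\log\Delta/\Delta}$, the second being zero if $\eta=1$. Together with \eqref{eq:step1}, this proves the theorem. \hfill\qedsymbol

\section{Proof of zero-freeness, Theorem \ref{th:zeros}} \label{se:zeros}

By Lemma \ref{le:disc}, it suffices to find a common zero-free neighborhood of each $w_0 \in (0,w_*]$. Fix $w_0$. Write $\phi_H=\phi_{H,w_0}$, and write $\phi^w_H$ for the complex measure $\phi_{H,w}$. By the hypothesis and monotonicity, there are $\alpha,M>0$ such that
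\begin{equation}
\phi_H\big[e^{2\alpha|C_x|}\big] \le M \qquad \text{for all } H \in \G_\Delta \text{ and all vertices } x. \label{eq:moment}
\end{equation}

\subsection{The constants and the inductive claim}
Let $c_1=2\Delta/\alpha$. We choose three constants in order. First, take an integer $R \ge 1$ so large that
\[
\theta := \frac{8\Delta MR^2}{\alpha}e^{-\alpha R}+c_1M\Delta^Re^{-\alpha R^2} \le \frac{1}{32w_0}.
\]
Next, take $\gamma>0$ so small that
\[
2\gamma\Delta \le \min(\alpha,R^{-2}), \qquad \Lambda^{\Delta^R} \le 2, \qquad \text{where } \Lambda := 1+\gamma(4\Delta R^2+c_1M).
\]
Finally, take $\delta \in (0,\gamma]$ so small that every $w=w_0e^\zeta$ with $\zeta \in \C$ and $|\zeta| \le \delta$ satisfies $|w-w_0| \le \min(w_0,\gamma/4)$, as well as
\begin{equation}
Z_H(w) \neq 0, \qquad |\phi^w_H(u \leftrightarrow v)-\phi_H(u \leftrightarrow v)| \le \gamma\theta, \label{eq:finite}
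\end{equation}
for all graphs $H$ with at most $\Delta^R$ vertices and all vertices $u,v$ of $H$. This is possible by continuity, as there are finitely many such graphs.

Fix such a $w$. We claim that every $G \in \G_\Delta$ satisfies $Z_G(w) \ne 0$ and, for each of its edges $e$,
\begin{equation}
\frac{Z_G(w)}{Z_{G-e}(w)}=\frac{Z_G(w_0)}{Z_{G-e}(w_0)}\,e^\xi \quad \text{for some } \xi \in \C \text{ with } |\xi| \le \gamma. \label{eq:claim}
\end{equation}
We induct on the number of edges, the edgeless case being trivial. Fix $G$ and an edge $e=uv$, and let $H_0=G-e$. By induction, the claim holds for all subgraphs of $H_0$.

\subsection{Complex cluster probabilities}
Let $H$ be a subgraph of $H_0$, and let $x \in S \subset V(H)$. Delete the at most $\Delta|S|$ edges meeting $S$ one at a time, applying \eqref{eq:claim} to each. This shows that $Z_{H-S}/Z_H$ changes by a factor $e^\xi$ with $|\xi| \le \gamma\Delta|S|$ when $w_0$ is replaced by $w$. The same is true of each monomial of $N_S$. By \eqref{eq:cluster},
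\[
|\phi^w_H(C_x=S)-\phi_H(C_x=S)| \le \phi_H(C_x=S)\big(e^{2\gamma\Delta|S|}-1\big).
\]
If $|S| \le R^2$, the last factor is at most $4\gamma\Delta R^2$. If $|S|>R^2$, convexity bounds it by $c_1\gamma e^{\alpha|S|} \le c_1\gamma e^{-\alpha R^2}e^{2\alpha|S|}$. In either case,
\begin{equation}
|\phi^w_H(C_x=S)-\phi_H(C_x=S)| \le \gamma\,\phi_H(C_x=S)\big(4\Delta R^2+c_1e^{-\alpha R^2}e^{2\alpha|S|}\big). \label{eq:complexcluster}
\end{equation}
In particular, \eqref{eq:moment} implies $\sum_S|\phi^w_H(C_x=S)| \le \Lambda$.

\subsection{Removing the clusters of a distant sphere}
Let $x_1,\ldots,x_J$ be the vertices at distance exactly $R$ from $u$ in $H_0$, so that $J \le \Delta^R$. For an induced subgraph $H$ of $H_0$ containing $u$, let
\[
p(H)=\phi_H(u \leftrightarrow v), \qquad p^w(H)=\phi^w_H(u \leftrightarrow v),
\]
both being zero if $v \notin V(H)$. For $0 \le j \le J$, let $D_j$ be the maximum of $|p^w(H)-p(H)|$ over all such $H$ that avoid $x_1,\ldots,x_j$.

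If $H$ avoids the whole sphere, the connected component of $u$ in $H$ has at most $\Delta^R$ vertices. Both $p(H)$ and $p^w(H)$ depend only on this component, so \eqref{eq:finite} gives $D_J \le \gamma\theta$.

We next bound $D_{j-1}$ in terms of $D_j$. Let $H$ avoid $x_1,\ldots,x_{j-1}$. If it also avoids $x_j$, then $|p^w(H)-p(H)| \le D_j$. Otherwise, we condition on the cluster of $x_j$. Abbreviate $\nu(S)=\phi_H(C_{x_j}=S)$, and set
\[
\chi(S) := \begin{cases} 1_{\{v \in S\}} & \text{if } u \in S, \\ p(H-S) & \text{if } u \notin S.\end{cases}
\]
Define $\nu^w$ and $\chi^w$ in the same way. Then $p(H)=\sum_S\nu(S)\chi(S)$ and $p^w(H)=\sum_S\nu^w(S)\chi^w(S)$. Both $\nu$ and $\nu^w$ have total mass one, so
\begin{equation}
p^w(H)-p(H)=\sum_S\nu^w(S)\big(\chi^w(S)-\chi(S)\big)+\sum_S\big(\nu^w(S)-\nu(S)\big)\big(\chi(S)-p(H)\big). \label{eq:split}
\end{equation}
The first sum has modulus at most $\Lambda D_j$, because $H-S$ avoids $x_1,\ldots,x_j$.

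For the second sum, monotonicity gives $\chi(S) \le p(H)$ whenever $u \notin S$. As $\chi-p(H)$ has mean zero under $\nu$ and is bounded by one in absolute value,
\[
\sum_S\nu(S)|\chi(S)-p(H)| = 2\sum_S\nu(S)\big(\chi(S)-p(H)\big)_+ \le 2\phi_H(u \leftrightarrow x_j) \le 2\phi_{H_0}(u \leftrightarrow x_j).
\]
Inserting this and \eqref{eq:complexcluster} into \eqref{eq:split}, and using \eqref{eq:moment}, we find
\begin{equation}
D_{j-1} \le \Lambda D_j+\gamma\Big(8\Delta R^2\,\phi_{H_0}(u \leftrightarrow x_j)+c_1Me^{-\alpha R^2}\Big). \label{eq:recursion}
\end{equation}
A cluster containing $u$ and some $x_j$ has at least $R$ vertices. Thus
\[
\sum_{j=1}^J\phi_{H_0}(u \leftrightarrow x_j) \le \phi_{H_0}\big[|C_u|1_{\{|C_u| \ge R\}}\big] \le \frac{M}{\alpha}e^{-\alpha R}.
\]
Iterating \eqref{eq:recursion} now yields $D_0 \le \Lambda^J(D_J+\gamma\theta) \le 4\gamma\theta$.

\subsection{Closing the induction}
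By \eqref{eq:edge} and $p(H_0) \in [0,1]$,
\[
\bigg|\frac{Z_G(w)}{Z_{H_0}(w)}-\frac{Z_G(w_0)}{Z_{H_0}(w_0)}\bigg| \le |w-w_0|+|w|D_0 \le \frac{\gamma}{4}+8w_0\theta\gamma \le \frac{\gamma}{2}.
\]
The real ratio is at least one, so the quotient of the two ratios is $1+t$ with $|t| \le \gamma/2 \le 1/2$. Hence $Z_G(w) \ne 0$, and \eqref{eq:claim} holds with $\xi=\log(1+t)$. \hfill\qedsymbol

\section{Proof of Theorem \ref{th:main} on approximate counting} \label{se:counting}

Let $L=\log(q-1) \ge \log 2$. For $u>0$ and $t=1+e^u$, the definition \eqref{def:thresholds} becomes
\begin{equation}
b_c(t)=\frac{2u}{1-e^{-u}}, \qquad \frac{b_c(t)}{t}=\frac{u}{\sinh u}. \label{eq:bc}
\end{equation}
We begin by comparing $\beta_o$ with the mean field critical point.

\begin{lemma} \label{le:betao}
We have $b_c(q) \le \Delta\beta_o(q,\Delta) \le (1+8\varepsilon)b_c(q)$.
\end{lemma}
\begin{proof}
Let $\lambda=1-2/\Delta \ge 1/3$. By \eqref{def:betao}, $\beta_o=\int_{\lambda L}^L(1-e^{-u})^{-1}du$. Thus $\Delta\beta_o$ lies between $2L/(1-e^{-L})=b_c(q)$ and $2L/(1-e^{-\lambda L})$. The ratio of these two bounds is
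\[
1+\frac{1-e^{-2L/\Delta}}{e^{\lambda L}-1} \le 1+\frac{2L/\Delta}{e^{L/3}-1} \le 1+\frac{8}{\Delta\sqrt L} \le 1+8\varepsilon,
\]
where we used $e^{L/3}-1 \ge L/3+L^2/18 \ge L^{3/2}/4$.
\end{proof}

\subsection{Proof of (i)}
Every graph in $\G_\Delta$ is a subgraph of a finite $\Delta$-regular simple graph: take two copies, join each vertex of degree less than $\Delta$ to its twin, and repeat. By monotonicity we may therefore assume that $G$ is $\Delta$-regular.

Since $\beta>0$, the hypothesis forces $\varepsilon<1/2000$. Let $\delta=990\,\varepsilon<1/2$ and $r=1+e^{(1-\delta)L} \in (2,q)$. By Lemma \ref{le:betao} and \eqref{eq:bc},
\[
b \le (1-2000\,\varepsilon)(1+8\varepsilon)b_c(q) \le (1-\delta)b_c(q) \le b_c(r),
\]
so Theorem \ref{th:proximity} applies.

We estimate the gain and the loss in its exponent. Let $u=(1-\delta)L$, and note that $u>1/3$. For $t \ge r$, \eqref{eq:bc} gives $b/t \le u/\sinh u \le (1+u^2/6)^{-1} \le 54/55$. Hence
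\[
\int_r^q\frac{t-b}{t^2}\,dt \ge \frac{1}{55}\log\frac qr = \frac1{55}\int_{(1-\delta)L}^L\frac{e^y}{1+e^y}\,dy \ge \frac{\delta L}{110}=9\varepsilon L.
\]
On the other hand, $b \le b_c(q) \le 4L$ and $\varepsilon L=\sqrt{L\log\Delta/\Delta} \ge 1/\Delta$. Hence
\[
\sqrt{\frac{8b\log\Delta}{\Delta}}+\frac2\Delta \le (\sqrt{32}+2)\,\varepsilon L \le 8\varepsilon L.
\]
Summing the bound of Theorem \ref{th:proximity} over sets of size $k$ gives $\phi_{G,w}(|C_x|=k) \le qe^{-\varepsilon Lk}$, and (i) follows.

\subsection{Proof of (ii) and (iii)}
Part (ii) follows from (i) and Theorem \ref{th:zeros}. The counting algorithm then follows from Lemma \ref{le:interpolation}.

To sample, use (i) to choose $k_0=O(\log(n/\tau))$ such that $\phi_{H,w}(|C_x|>k_0) \le \tau/n$ for all $H \in \G_\Delta$ and all $x$. Start with $H=G$, and pick a vertex $x$ of $H$. List all connected sets $S \ni x$ with $|S| \le k_0$, and compute each $N_S(w)$ by enumeration. This takes time $e^{O(k_0)}$, which is polynomial in $n/\tau$. Use the counting algorithm to evaluate the probabilities \eqref{eq:cluster} to relative accuracy $\tau/n$, normalize them, and draw $S$. Give $S$ a uniformly random color, replace $H$ by $H-S$, and repeat until no vertices remain.

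With exact probabilities and no truncation, this procedure would produce $\rho_{G,\beta}$. There are at most $n$ steps, each with total variation error $O(\tau/n)$. Rescaling $\tau$ by a constant completes the proof. \hfill\qedsymbol

\section{Proof of Theorem \ref{th:mixing} on the Glauber dynamics} \label{se:mixing}

Write $g=g_{\bar b}$. The function $g_b(u)$ is increasing in $u$, and increasing in $b$ when $u>0$. Thus $0<g(u)<u$ on $(0,1]$. Since $g_b'(0)=b/q$, we also have $\bar b<b_s(q) \le q$.

Local fields satisfy $\sum_im^i=0$. For any such $m \in \R^q$, Jensen's inequality gives $\sum_{j \ne i}e^{bm^j} \ge (q-1)e^{-bm^i/(q-1)}$, and so
\begin{equation}
\pi^i(m) \le \frac1q+g(u) \qquad \text{whenever } m^i \le u \text{ and } u \ge 0. \label{eq:softmax}
\end{equation}
This drives the independent projection \eqref{def:projection} to the uniform law, on any graph and from any start. We first show that the true local fields follow it.

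\subsection{Relaxation of the local fields}

Constants in this section do not depend on $\Delta$, on $\beta \le \bar b/\Delta$, on $G \in \G_\Delta$, or on the initial configuration.

\begin{lemma} \label{le:relax}
For each $\delta \in (0,1)$ there exists $T_1$ with the following property. For each $T>T_1$ there are $C,c>0$ such that, for every vertex $x$,
\[
\PP\Big(\max_i m^i_x(X_t)>\delta \text{ for some } t \in [T_1,T]\Big) \le Ce^{-c\Delta}.
\]
\end{lemma}
\begin{proof}
Abbreviate $m_y(t)=m_y(X_t)$. By Dynkin's formula,
\begin{equation}
dm^i_y(t)=\bigg(\sum_{y'}A_{yy'}\Big(\pi^i(m_{y'}(t))-\frac1q\Big)-m^i_y(t)\bigg)dt+dM^i_y(t), \label{eq:dynkin}
\end{equation}
where $M^i_y$ is a martingale started from zero. Without this martingale, \eqref{eq:dynkin} is the equation solved by the fields of the independent projection. The jumps of $M^i_y$ are at most $1/\Delta$, and its predictable quadratic variation is at most $t(AA^\top)_{yy} \le t/\Delta$. Bernstein's inequality for martingales \cite[Lemma 2.1]{vdG} gives, for $\eta>0$,
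\begin{equation}
\PP\Big(\sup_{t \le T}|M^i_y(t)|>\eta\Big) \le 2\exp\Big(-\frac{\Delta\eta^2}{2(T+\eta)}\Big). \label{eq:bernstein}
\end{equation}

Choose $\eta \in (0,1)$ such that $g(u)+4\eta \le u$ on $[\delta,1]$. Set $T_0=\log(1/\eta)$, $J=\lceil 1/\eta\rceil$, $T_1=JT_0$, and $u_j=\max(\delta,1-j\eta)$. Work on the event that $\sup_{t \le T}|M^i_y(t)| \le \eta$ for all colors $i$ and all $y \in B_J(x)$. By \eqref{eq:bernstein} and $|B_J(x)| \le \Delta^{J+1}$, its complement has probability at most $Ce^{-c\Delta}$. On this event, integration by parts gives $|\int_s^te^{-(t-t')}dM^i_y(t')| \le 2\eta$ for $s \le t \le T$.

We show by induction on $j \le J$ that
\[
m^i_y(t) \le u_j \qquad \text{for all } i, \ \ y \in B_{J-j}(x), \ \ t \in [jT_0,T].
\]
This is trivial for $j=0$. Suppose it holds for some $j<J$, and take $y \in B_{J-j-1}(x)$ and $t \in [(j+1)T_0,T]$. Solve \eqref{eq:dynkin} from time $jT_0$, and apply \eqref{eq:softmax} at the neighbors of $y$. Since the row sums of $A$ are at most one,
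\[
m^i_y(t) \le e^{-T_0}+g(u_j)+2\eta \le u_j-\eta \le u_{j+1}.
\]
The case $j=J$ proves the lemma, as $u_J=\delta$.
\end{proof}

\subsection{Contraction}
We first bound the sensitivity of the update rule. The derivative of $\pi^i(m)$ in a direction $\xi \in \R^q$ is $b\pi^i(m)(\xi^i-\bar\xi)$, where $\bar\xi=\sum_j\pi^j(m)\xi^j$. Suppose $\xi=e_k-e_l$ is a difference of two coordinate vectors, and by symmetry that $\bar\xi \ge 0$. Then only the $k$th component of the derivative can be positive. Its total variation norm is therefore $b\pi^k(m)(1-\bar\xi) \le b\max_i\pi^i(m)$.

For two configurations $\sigma$ and $\sigma'$, the vector $m_x(\sigma)-m_x(\sigma')$ is a sum of such directions, with weight $A_{xy}$ for each $y$ at which they disagree. Integrating along the segment between the two fields gives
\begin{equation}
\|\pi(m_x(\sigma))-\pi(m_x(\sigma'))\|_{\TV} \le \bar b\sum_yA_{xy}1_{\{\sigma_y \ne \sigma'_y\}}. \label{eq:lipschitz}
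\end{equation}
Choose $\delta \in (0,1)$ such that $\theta := \bar b(1/q+\delta)<1$. If all coordinates of both fields are at most $\delta$, the same holds along the segment. By \eqref{eq:softmax}, the constant $\bar b$ in \eqref{eq:lipschitz} may then be replaced by $\theta$.

Let $T_1$ be given by Lemma \ref{le:relax} for this $\delta$, and choose $T>T_1$ such that
\[
e^{\bar bT_1}e^{-(1-\theta)(T-T_1)} \le 1/4.
\]
Start two copies $X$ and $X'$ of the dynamics from configurations which differ only at a vertex $v$. Use the same clocks for both, and couple each update optimally. Let $d_x(t)$ be the probability that they disagree at $x$ at time $t$. Then
\begin{equation}
\dot d_x(t)=-d_x(t)+\E\|\pi(m_x(X_t))-\pi(m_x(X'_t))\|_{\TV}. \label{eq:disagree}
\end{equation}
By \eqref{eq:lipschitz}, $\dot d \le \bar bAd$ coordinatewise, so $d(t) \le e^{\bar btA}1_{\{v\}}$. The column sums of $A$ are at most one. Thus $\|d(T_1)\|_1 \le e^{\bar bT_1}$, and for any integer $R \ge 1$ and $t \le T$,
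\[
\sum_{x \notin B_R(v)}(Ad(t))_x \le \sum_{j \ge R}\frac{(\bar bT)^j}{j!}.
\]

Now let $t \in [T_1,T]$. For $x \in B_R(v)$, Lemma \ref{le:relax} applied to both copies bounds the expectation in \eqref{eq:disagree} by $\theta(Ad(t))_x+2Ce^{-c\Delta}$. For the other vertices we use \eqref{eq:lipschitz}. Summing over $x$,
\[
\frac{d}{dt}\|d(t)\|_1 \le -(1-\theta)\|d(t)\|_1+2C\Delta^{R+1}e^{-c\Delta}+\bar b\sum_{j \ge R}\frac{(\bar bT)^j}{j!}.
\]
Choose first $R$ and then $\Delta_0$ so that the last two terms sum to at most $(1-\theta)/4$ for all $\Delta \ge \Delta_0$. Gr\"onwall's inequality gives $\|d(T)\|_1 \le 1/2$.

By the triangle inequality along Hamming geodesics, running the dynamics for time $T$ contracts the Wasserstein distance for the Hamming metric by a factor $1/2$. This distance is at most $n$ and dominates total variation. As $\rho_{G,\beta}$ is invariant, the theorem follows. \hfill\qedsymbol

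\end{document}
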